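\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\B}{\mathbb B}
\newcommand{\I}{\mathcal I}
\newcommand{\U}{\mathcal U}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}

\begin{document}

\title[Strongly interacting solitons]{Strongly interacting solitons for the mass-supercritical NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
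We consider the focusing mass-supercritical, energy-subcritical NLS in dimensions $d\le3$ with power $p\ge3$. There is a known solution that splits into two copies of the ground state at logarithmic distance. We classify all solutions that converge in $H^1$ to two diverging copies of the ground state, with no assumption on symmetry, on the phases, or on the rate of convergence. Modulo symmetries they form a two-parameter family, whose members differ from one another by exponentially small terms. In one dimension, we also determine the asymptotic phases and distances for any number of solitons.
\end{abstract}

\maketitle

\section{Introduction}

We consider the focusing nonlinear Schr\"odinger equation
\begin{equation}\tag{NLS}\label{NLS}
(i\partial_t+\Delta)u=-f(u),\qquad f(u)=|u|^{p-1}u,\qquad u(t)\in H^1(\R^d),
\end{equation}
under the standing assumption
\[
d\le3,\qquad p\ge3,\qquad 0<s_c:=\tfrac d2-\tfrac2{p-1}<1.
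\]
This covers every mass-supercritical power for $d=1,2$, and the powers $3\le p<5$ for $d=3$. The flow conserves the energy and the mass,
\[
E(u)=\int\tfrac12|\nabla u|^2-F(u)\,dx,\qquad M(u)=\int|u|^2\,dx,\qquad F(u)=\tfrac{|u|^{p+1}}{p+1}.
\]
Let $Q$ be the ground state, that is, the positive radial $H^1$ solution of $-\Delta Q+Q=Q^p$, and set $M_0=M(Q)$. This paper is about solutions that resolve into several copies of the soliton $e^{it}Q$.

\begin{definition}\label{D}
Let $N\ge2$. A solution $u\in C([T,\infty);H^1)$ of \eqref{NLS} is an \emph{$N$-cluster} if there are functions $\theta_j(t)\in\R$ and $x_j(t)\in\R^d$ such that, as $t\to\infty$,
\[
\Big\|u(t)-\sum_{j=1}^Ne^{i\theta_j(t)}Q(\cdot-x_j(t))\Big\|_{H^1}\to0\quad\text{and}\quad \min_{j\ne k}|x_j(t)-x_k(t)|\to\infty.
\]
We identify two solutions if they agree for large $t$.
\end{definition}

By scaling and Galilean invariance, this describes solitons with any common frequency and any common velocity.

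When the velocities are distinct, the interactions decay exponentially in time. Multi-solitons of that kind were constructed in \cite{MM,CMM,Combet}; for uniqueness results see \cite{CF}, and \cite{CJ} for the Klein--Gordon equation. In a cluster, by contrast, the interactions drive the motion. The first examples were the multiple-pole solutions of the integrable cubic equation \cite{ZS}. Strongly interacting bubbles for the mass-critical equation were constructed in \cite{MR}. In our setting the following is known.

\begin{theorem}[Existence, \cite{Nguyen}]\label{T:N}
There exists a $2$-cluster. It satisfies $\theta_1=\theta_2$, $x_1=-x_2$ and $|x_1-x_2|=(2+o(1))\log t$.
\end{theorem}

This raises the question of which other clusters exist. The corresponding question has been studied for several real-valued models: the supercritical gKdV equation \cite{J}, scalar fields in one dimension \cite{JKL,JL}, and the damped Klein--Gordon equation \cite{CMYZ}. There the sign of the force between two solitons is fixed. For \eqref{NLS}, the force is proportional to the cosine of the relative phase, which is itself a dynamical variable. A priori, the solitons could alternate forever between attraction and repulsion, and for $d\ge2$ they could also rotate around each other. Symmetry can freeze the relative phase, as for the odd threshold solutions of \cite{GI}. To our knowledge, no classification of clusters has been obtained for a non-integrable NLS without such an assumption.

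To state our results, we introduce the interaction function
\[
\I(r)=\int Q^p(x)\,Q(x-re_1)\,dx=(\kappa+o(1))\,r^{-\frac{d-1}2}e^{-r},\qquad\kappa>0.
\]
Our first result shows that the logarithmic regime is the only one.

\begin{theorem}[Logarithmic law]\label{T:log}
Let $u$ be an $N$-cluster, where $N=2$ or $d=1$. If $d=1$, label the solitons so that $x_1<\dots<x_N$. Then for $1\le k<N$ we have $e^{i(\theta_{k+1}-\theta_k)}\to1$ and
\[
|x_{k+1}-x_k|=2\log t-\tfrac{d-1}2\log(2\log t)+\log\tfrac{4\kappa}{k(N-k)M_0}+o(1).
\]
\end{theorem}

For $N=2$ we can list all the solutions. Define $r_*$ and $x_j^*$ by
\[
\dot r_*=4\sqrt{\I(r_*)/M_0},\quad r_*(0)=0,\qquad x_j^*(t)=\tfrac{(-1)^j}2r_*(t)e_1.
\]
Let $-\lambda<0$ be the stable eigenvalue of the linearization around the soliton, with eigenfunction $Y^-$ (see Lemma~\ref{L:spec}).

\begin{theorem}[Special solutions]\label{T:ex}
There is a family of $2$-clusters $U^c$, $c=(c_1,c_2)\in\R^2$, with the following properties for large $t$:
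\begin{itemize}
\item $\|U^c(t)-e^{it}\sum_jQ(\cdot-x_j^*)\|_{H^1}\lesssim_{\eta,c}t^{-1+\eta}$ for every $\eta>0$;
\item $\|U^c(t)-U^0(t)-e^{(i-\lambda)t}\sum_jc_jY^-(\cdot-x_j^*)\|_{H^1}\lesssim_ct^{-1/2}e^{-\lambda t}$;
\item $U^c$ is invariant under the orthogonal maps fixing $e_1$, and $U^{(c_1,c_2)}(t,-x)=U^{(c_2,c_1)}(t,x)$.
\end{itemize}
\end{theorem}

\begin{theorem}[Classification]\label{T:cl}
If $u$ is a $2$-cluster, then
\[
u(t,x)=e^{i\theta}U^c\big(t+s,\cO(x-x_0)\big)
\]
for some $\theta,s\in\R$, $x_0\in\R^d$, $\cO\in O(d)$ and $c\in\R^2$. The pair $(c_1,c_2)$ is determined by $u$ up to order.
\end{theorem}

In particular, every $2$-cluster is symmetric about an axis. We do not construct or classify clusters with $N\ge3$. We also do not treat $\frac73<p<3$ in dimension three, as we use $f\in C^3$. The assumption $s_c>0$ is essential to the proof, since it provides the sign of the second term in \eqref{energy}.

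An $N$-cluster has action $\cS:=E+\frac12M$ equal to exactly $N\cS(Q)$, and we treat it as a threshold solution. We follow the scheme that Ardila and Murphy \cite{AM} used for the cubic-quintic NLS, which goes back to \cite{DM,DR}; no result of \cite{AM} is needed. In this scheme, the conservation laws bound the modulation errors by one scalar $\delta(t)$, a modulated virial quantity determines the behavior of $\delta$, and the spectrum of the linearized operator turns exponential convergence into uniqueness. Here $\delta^2$ is the size of the interaction.

The paper is organized as follows. Sections~\ref{S:pre} and~\ref{S:spec} collect nonlinear estimates and spectral facts. In Section~\ref{S:mod}, we derive an $N$-body system for the positions and phases. The localized corrections used there are in the spirit of \cite{RS,J}. In Section~\ref{S:log}, we find a normalized virial that is almost monotone whatever the phases do. It is modeled on the Sundman--McGehee function for total collisions in celestial mechanics \cite{McG}, and it yields Theorem~\ref{T:log}. Section~\ref{S:con} constructs the solutions $U^c$. Section~\ref{S:uni} shows that two clusters are exponentially close after applying symmetries, by comparing them in modulation coordinates as in \cite{JKL}. The main theorems are deduced in Section~\ref{S:pf}.

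\subsection*{Notation}
We write $\ip gh=\RE\int g\bar h$, $\|\cdot\|=\|\cdot\|_{H^1}$ and $P(g)=\IM\int\bar g\nabla g$. Derivatives of $f$ are taken over $\R$; thus $f'(g)$ is symmetric and $|f^{(k)}(g)|\lesssim|g|^{p-k}$ for $k\le3$. The symbol $o(\cdot)$ refers to $t\to\infty$. A bound by $t^{-a+}$ or $\delta^{a-}$ means a bound by $C_\eta t^{-a+\eta}$ or $C_\eta\delta^{a-\eta}$ for every $\eta>0$. Constants may depend on the solutions under consideration.

\section{Preliminaries}\label{S:pre}

\subsection{Local theory}
Let $(q,\rho)=(\infty,2),(4,4),(2,6)$ for $d=1,2,3$, respectively. Set
\[
S(t)=(L^\infty H^1\cap L^qW^{1,\rho})([t,t+1]\times\R^d),\qquad S^*(t)=L^1H^1([t,t+1]\times\R^d).
\]
Solutions of \eqref{NLS} belong to $S(t)$, and the Strichartz estimates \cite{Caz,KT} give
\begin{equation}\label{Str}
\|w\|_{S(t)}\lesssim\|w(t)\|+\|(i\partial_t+\Delta)w\|_{S^*(t)}.
\end{equation}
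The differential identities below are justified by the usual regularization.

\begin{lemma}\label{L:nl}
For $g,h,k$ in a bounded subset of $S=S(t)$,
\begin{align*}
\|f(g+h+k)-f(g+h)-f(g+k)+f(g)\|_{S^*}&\lesssim\|h\|_S\|k\|_S,\\
\|f(g+h)-f(g+k)-f'(g)(h-k)\|_{S^*}&\lesssim(\|h\|_S+\|k\|_S)\|h-k\|_S.
\end{align*}
\end{lemma}

\begin{proof}
Both expressions are averages of terms $f''(g_0)(g_1,g_2)$. Such a term and its gradient are bounded by products of one factor $|g_l|+|\nabla g_l|$ and $p-1$ undifferentiated factors, counted with real multiplicity. We place the former in $L^qL^\rho$. We place the latter in $L^\infty L^\infty$ if $d=1$, in $L^\infty L^{4(p-1)}$ if $d=2$, and in $L^8L^{3(p-1)}$ if $d=3$. In the last case $6\le3(p-1)<12$, so the norm is controlled by $S$.
\end{proof}

\subsection{The ground state}
We recall from \cite{GNN,Caz} that $Q(x)=(c_Q+o(1))|x|^{-\frac{d-1}2}e^{-|x|}$ as $|x|\to\infty$, and that all derivatives of $Q$ are $O(Q)$. Differentiating the factor $Q^p$ and using dominated convergence, we obtain
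\begin{equation}\label{I}
(-1)^k\I^{(k)}(r)=(\kappa+o(1))r^{-\frac{d-1}2}e^{-r}\quad(0\le k\le3),\qquad\kappa=c_Q\int Q^pe^{x\cdot e_1}dx.
\end{equation}
In particular, $\ddot r_*=\frac8{M_0}\I'(r_*)$, $t^2\I(r_*)\to\frac{M_0}4$ and $t\dot r_*\to2$. The rescaled ground state $Q_\omega=\omega^{\frac1{p-1}}Q(\sqrt\omega\,\cdot)$ has mass $\omega^{-s_c}M_0$.

\subsection{An ODE lemma}
Let $\B_k=\left(\begin{smallmatrix}0&1\\k&1\end{smallmatrix}\right)$. Its eigenvalues are the roots of $\beta(\beta-1)=k$.

\begin{lemma}\label{L:ode}
Suppose $k(t)\to k_\infty$ and the eigenvalues of $\B_{k_\infty}$ have real part greater than $-\alpha$. If $t\dot W=\B_{k(t)}W+g$ and $t^\alpha W$ is bounded, then for large $t$,
\[
|W(t)|\lesssim\int_t^\infty(s/t)^\alpha|g(s)|\,\frac{ds}s.
\]
Conversely, if this integral converges, then the equation has a solution obeying the bound.
\end{lemma}

\begin{proof}
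The propagator from time $s$ back to time $t\le s$ is $O((s/t)^{\alpha'})$ for some $\alpha'<\alpha$. Apply Duhamel's formula from $s=\infty$.
\end{proof}

\section{Spectral properties of the linearized operator}\label{S:spec}

Writing $u=e^{it}(Q+h)$ and linearizing gives $\partial_th=-iLh$, where $L=-\Delta+1-f'(Q)$. The following facts are standard; see \cite{W,Kwong,DR,CMM,CFR}.

\begin{lemma}\label{L:spec}
The kernel of $L$ is spanned by $iQ$ and the $\partial_lQ$. There are $\lambda>0$ and smooth radial functions $Y^\pm$, which are $O(e^{-|x|})$ together with their derivatives, such that $-iLY^\pm=\pm\lambda Y^\pm$ and $\ip{Y^-}{iY^+}\ne0$. On the subspace $\ip h{iY^+}=\ip h{iY^-}=0$, which contains $\ker L$, the form $\ip{Lh}h$ is coercive in $H^1$ modulo $\ker L$.
\end{lemma}

For $z_j=(\theta_j,x_j,\omega_j,\xi_j)$, define
\[
g[z_j](x)=e^{i\theta_j+i\xi_j\cdot(x-x_j)}\omega_j^{\frac1{p-1}}g\big(\sqrt{\omega_j}(x-x_j)\big),\quad R_j=Q[z_j],\quad Y_j^\pm=Y^\pm[z_j].
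\]
Then $R_j$ solves \eqref{NLS} when $\dot z_j=Z(z_j):=(\omega_j+|\xi_j|^2,2\xi_j,0,0)$. Let $H_j=-\Delta-f'(R_j)$, and let $\alpha$ denote a component of $z_j$. The symmetries of the equation give
\begin{equation}\label{id}
\begin{aligned}
-\Delta R_j-f(R_j)&=i\partial_zR_j\cdot Z,\\
H_j\partial_\alpha R_j&=i\partial_\alpha\partial_zR_j\cdot Z+i\partial_zR_j\cdot\partial_\alpha Z,\\
H_jY_j^\pm&=i\partial_zY_j^\pm\cdot Z\pm i\lambda\omega_jY_j^\pm.
\end{aligned}
\end{equation}

For $z=(z_1,\dots,z_N)$, we set
\begin{gather*}
R=\sum_jR_j,\qquad H=-\Delta-f'(R),\qquad\Psi=f(R)-\sum_jf(R_j),\\
r=\min_{j\ne k}|x_j-x_k|,\qquad\delta=\I(r)^{1/2},\qquad n=\sum_j|\xi_j|+|\omega_j-1|,\\
\U=\sum_{j<k}\I(|x_j-x_k|)\cos(\theta_j-\theta_k),\qquad a_j^\pm(w)=\ip w{iY_j^\mp},\qquad b_\alpha(w)=\ip w{i\partial_\alpha R}.
\end{gather*}
We will always have $n\to0$ and $r\to\infty$.

The matrix $\Omega=(\ip{i\partial_\beta R}{\partial_\alpha R})_{\alpha\beta}$ is antisymmetric. Up to $o(1)$, its only nonzero entries are $\pm s_cM_0/2$, pairing $\theta_j$ with $\omega_j$, and $\pm M_0/2$, pairing $x_j$ with $\xi_j$. Thus $\Omega$ is uniformly invertible.

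\begin{lemma}\label{L:coer}
For $n$ and $1/r$ small, $\ip{(H+1)w}w\ge c\|w\|^2-C(|a(w)|^2+|b(w)|^2)$ for some $c,C>0$.
\end{lemma}

\begin{proof}
For a single soliton with $n=0$, this follows from Lemma~\ref{L:spec}, as $b$ is injective on $\ker L$. In general, take $\sum_{j=0}^N\chi_j^2=1$ with $|\nabla\chi_j|\lesssim1/r$, where for $j\ge1$ the function $\chi_j$ equals one for $|x-x_j|\le r/8$ and vanishes for $|x-x_j|\ge r/4$. Apply the single soliton bound to $\chi_jw$ for $j\ge1$. On the support of $\chi_0$ the potential is $o(1)$. All errors are $o(1)\|w\|^2$.
\end{proof}

\begin{lemma}[Interactions]\label{L:int}
\textup{(i)} The functions $\Psi$, $\partial_z\Psi$, $(f'(R)-f'(R_j))\partial_\alpha R_j$ and $(f'(R)-f'(R_j))Y_j^\pm$ are $O(\delta^{2-})$ in $H^1$. The $z$-derivatives of the third are $O(\delta^{2-})$ in $L^2$.

\textup{(ii)} $\cS(R)=\sum_j\cS(R_j)-\U+O(n\delta^{2-}+\delta^{4-})$.

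\textup{(iii)} Let $\alpha$ be $\theta_j$ or a component of $x_j$. Then $\ip\Psi{\partial_\alpha R}-\partial_\alpha\U$ and its derivatives in the phases and positions are $O(n\delta^{2-}+\delta^{4-})$. Its derivatives in the $\omega_k$ and $\xi_k$ are $O(\delta^{2-})$.
\end{lemma}

\begin{proof}
Fix $\eta>0$ and let $q_j=e^{-(1-\eta)|x-x_j|}$. Then $R_j$, $Y_j^\pm$ and their derivatives in $x$ and $z$ are $O(q_j)$. At a given point, let $x_l$ be the nearest center, and expand $f$ or $F$ around $R_l$. This bounds all the functions in (i), with the stated derivatives, by $\sum_{j\ne k}q_jq_k$. Since $p\ge3$, it also bounds
\[
F(R)-\sum_jF(R_j)-\sum_{j\ne k}\RE f(R_j)\overline{R_k}\qquad\text{and}\qquad\Big(\Psi-f'(R_j)\sum_{k\ne j}R_k\Big)\overline{\partial_\alpha R_j},
\]
as well as the $z$-derivatives of the latter, by $\sum_{j\ne k}q_j^2q_k^2$. As $\eta$ is arbitrary, we obtain (i), and these two terms contribute $O(\delta^{4-})$.

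Next, $\ip{f'(R_j)R_k}{\partial_\alpha R_j}=\partial_\alpha\ip{f(R_j)}{R_k}$. When $n=0$, both $\ip{f(R_j)}{R_k}$ and $\ip{(1-\Delta)R_j}{R_k}$ equal $\I(|x_j-x_k|)\cos(\theta_j-\theta_k)$. All $z$-derivatives of these two pairings are $O(\delta^{2-})$. The mean value theorem in $(\omega,\xi)$ now gives (ii) and (iii).
\end{proof}

\section{Modulation analysis}\label{S:mod}

In this section $u$ is an $N$-cluster. Our goal is the following.

\begin{proposition}\label{P:mod}
For large $t$ there are $C^1$ parameters $z(t)$ such that $u=R+\eps$ and $b(\eps)=0$. The phases and positions agree with those of Definition~\ref{D} up to $o(1)$ and relabeling. With $m=\dot z-Z(z)$, we have
\begin{gather}
\|\eps\|+n\lesssim\delta,\qquad|m|+|a(\eps)|\lesssim\delta^{2-},\label{size}\\
\tfrac{M_0}2\sum_j|\xi_j|^2+\tfrac{s_cM_0}4\sum_j(\omega_j-1)^2+c\|\eps\|^2\le\U+o(\delta^2)\label{energy}
\end{gather}
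for some $c>0$. Moreover, there are $\cM_j=M(R_j)+O(\delta^2)$ and $\cP_j=P(R_j)+O(\delta^2)$ such that
\begin{equation}\label{Newton}
\dot\cM_j=-2\partial_{\theta_j}\U+o(\delta^2),\qquad\dot\cP_j=2\partial_{x_j}\U+o(\delta^2).
\end{equation}
\end{proposition}

Since $\Omega$ is invertible, the implicit function theorem provides the parameters, with $\|\eps\|+n\to0$. By \eqref{id},
\begin{equation}\label{eqeps}
i\partial_t\eps=H\eps-\Psi-\cN-i\partial_zR\cdot m,\qquad\cN=f(R+\eps)-f(R)-f'(R)\eps,
\end{equation}
and $\|\cN\|_{H^{-1}}\lesssim\|\eps\|^2$. We begin with two identities for the linear equation.

\begin{lemma}\label{L:ab}
Suppose $i\partial_tw=Hw+h$, and let $\alpha$ be a component of $z_j$. Then
\begin{align*}
\dot a_j^\pm&=\pm\lambda\omega_ja_j^\pm+O\big(\|h\|_{H^{-1}}+(|m|+\delta^{2-})\|w\|\big),\\
\dot b_\alpha&=-\partial_\alpha Z\cdot b+\ip w{(f'(R)-f'(R_j))\partial_\alpha R+i\partial_\alpha\partial_zR\cdot m}-\ip h{\partial_\alpha R}.
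\end{align*}
\end{lemma}

\begin{proof}
Use $\ip{\partial_tw}{ig}=-\ip w{Hg}-\ip hg$, together with \eqref{id} and Lemma~\ref{L:int}(i).
\end{proof}

Taking $w=\eps$ in the second identity gives the modulation system
\begin{equation}\label{modsys}
\begin{gathered}
(\Omega m)_\alpha=-\ip\Psi{\partial_\alpha R}-\cE_\alpha,\\
\cE_\alpha=\ip\cN{\partial_\alpha R}+\ip\eps{(f'(R)-f'(R_j))\partial_\alpha R+i\partial_\alpha\partial_zR\cdot m}.
\end{gathered}
\end{equation}
In particular, $|m|\lesssim\|\eps\|^2+\delta^{2-}$. The entries of $\Omega$ that couple different solitons are $O(\delta^{2-})$, as are their $z$-derivatives. Apart from the contribution of these entries,
\begin{equation}\label{rows}
(\Omega m)_{\theta_j}=\tfrac12\tfrac d{dt}M(R_j)\qquad\text{and}\qquad(\Omega m)_{x_j}=-\tfrac12\tfrac d{dt}P(R_j).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{P:mod}]
\textbf{Step 1. The action.} Letting $t\to\infty$ shows that $\cS(u)=N\cS(Q)$. Since $\frac d{d\omega}\cS(Q_\omega)=\frac{1-\omega}2\frac d{d\omega}M(Q_\omega)$, we have
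\[
\cS(R_j)=\cS(Q)+\tfrac{M_0}2|\xi_j|^2+\tfrac{s_cM_0}4(\omega_j-1)^2+O(n^3).
\]
By \eqref{id} and $b(\eps)=0$, we also have $\ip{\cS'(R)}\eps=-\ip\Psi\eps$. Expanding $\cS(R+\eps)$ and using Lemmas~\ref{L:coer} and~\ref{L:int}, we bound the left side of \eqref{energy} by
\begin{equation}\label{pre}
\U+C|a(\eps)|^2+O\big((n+\|\eps\|)\delta^{2-}+\delta^{4-}+(n+\|\eps\|)^3\big).
\end{equation}
Hence $n+\|\eps\|\lesssim\delta+|a(\eps)|$.

\textbf{Step 2. The hyperbolic modes.} Fix a small $\eta>0$, and put $J=\delta^{2-\eta}$ and $A^\pm=|a^\pm(\eps)|$. Since $\dot r=o(1)$, we have $\dot J=o(J)$. By Lemma~\ref{L:ab} and Step 1,
\[
\pm\dot A^\pm\ge\tfrac34\lambda A^\pm-C\big((A^+)^2+(A^-)^2+J\big).
\]
For $K$ large, the function $g=A^+-A^--KJ$ therefore satisfies $\dot g\ge\frac\lambda2g$ at large times. As $g$ is bounded, $g\le0$. It follows that $\dot A^-\le-\frac\lambda2A^-+CJ$, and so $A^\pm\lesssim J$. Together with \eqref{pre}, this proves \eqref{size} and \eqref{energy}.

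\textbf{Step 3. The forces.} Let $\varphi_j=\varphi((x-x_j)/r)$, where $\varphi$ is smooth, equals one for $|x|\le\frac18$, and vanishes for $|x|\ge\frac14$. Define
\[
\cM_j=M(R_j)+\int\varphi_j|\eps|^2,\qquad\cP_j=P(R_j)+\IM\int\varphi_j\bar\eps\nabla\eps.
\]
We differentiate using \eqref{eqeps}--\eqref{rows} and Lemma~\ref{L:int}. Every term containing a derivative of $\varphi_j$ is $O(\|\eps\|^2/r)=o(\delta^2)$; this includes the whole contribution of $\Delta\eps$. In the pairings with $\cN$ we may replace $R_j$ by $\varphi_jR$, as the difference is $O(e^{-r/9})$ in $H^2$. Writing $g=f(R+\eps)-f(R)$, we obtain
\begin{align*}
\tfrac12\dot\cM_j&=-\partial_{\theta_j}\U-\ip\cN{i\varphi_jR}-\ip g{i\varphi_j\eps}+o(\delta^2),\\
\tfrac12\dot\cP_j&=\partial_{x_j}\U-\ip\cN{\varphi_j\nabla R}-\ip g{\varphi_j\nabla\eps}+o(\delta^2).
\end{align*}
In the first line the two pairings cancel, because $\RE f(v)\overline{iv}=0$ and $f'(R)(iR)=if(R)$. In the second line they add up to
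\[
-\int\varphi_j\nabla\big[F(R+\eps)-F(R)-\RE f(R)\bar\eps\big]=O(\|\eps\|^2/r).
\]
This proves \eqref{Newton}.
\end{proof}

\section{Convergence to the logarithmic regime}\label{S:log}

\subsection{The normalized virial}
Suppose $N=2$ or $d=1$. If $d=1$, order the solitons and let $e=1$; otherwise let $e=(x_2-x_1)/r$. For $1\le k<N$, set
\[
I_k=\I(|x_{k+1}-x_k|),\qquad\vartheta_k=\theta_{k+1}-\theta_k,
\]
so that $\delta^2=\max_kI_k$.

\begin{proposition}\label{P:log}
We have $e^{i\vartheta_k}\to1$, $t^2I_k\to\frac14k(N-k)M_0$ and $\|\eps\|=o(1/t)$.
\end{proposition}

\begin{proof}
\textbf{Step 1. The reduced system.} Let $\A$ be the $(N-1)\times(N-1)$ matrix with $2$ on the diagonal and $-1$ next to it. Define $\pi,\mu\in\R^{N-1}$ by
\[
(\A\pi)_k=\tfrac2{M_0}\,e\cdot(\cP_{k+1}-\cP_k),\qquad(\A\mu)_k=-\tfrac1{s_cM_0}(\cM_{k+1}-\cM_k).
\]
Interactions between non-neighbors are $O(\delta^{4-})$, and $|\dot e|\lesssim\delta/r$. Thus Proposition~\ref{P:mod} and \eqref{I} give $|\pi|+|\mu|\lesssim\delta$ and
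\begin{equation}\label{red}
\begin{aligned}
\dot I_k&=-\big((\A\pi)_k+o(\delta)\big)I_k,&\dot\pi_k&=-\tfrac4{M_0}I_k\cos\vartheta_k+o(\delta^2),\\
\dot\vartheta_k&=(\A\mu)_k+o(\delta),&\dot\mu_k&=-\tfrac2{s_cM_0}I_k\sin\vartheta_k+o(\delta^2).
\end{aligned}
\end{equation}
If $(\A\pi)_k=v_{k+1}-v_k$, then $\A\pi\cdot\pi=\sum_j(v_j-\bar v)^2\le\sum_jv_j^2$, where $\bar v$ is the mean. Hence \eqref{energy} implies, with a new $c>0$,
\begin{equation}\label{reden}
\tfrac12\A\pi\cdot\pi+s_c\,\A\mu\cdot\mu+c\|\eps\|^2\le\tfrac4{M_0}\sum_kI_k\cos\vartheta_k+o(\delta^2).
\end{equation}

\textbf{Step 2. Almost monotonicity.} Let $\sigma_k=\frac12k(N-k)$, so that $\A\sigma=(1,\dots,1)$. Define
\[
\sigma_*=\sum_k\sigma_k,\qquad\Pi=\sum_k\pi_k=\A\sigma\cdot\pi,\qquad\rho=-\sigma_*^{-1}\sum_k\sigma_k\log I_k,\qquad V=e^{\rho/2}\Pi.
\]
By \eqref{red}, we have $\dot\rho=\Pi/\sigma_*+o(\delta)$ and
\[
\dot V=-e^{\rho/2}\big(\Lambda+o(\delta^2)\big),\qquad\Lambda:=\tfrac4{M_0}\sum_kI_k\cos\vartheta_k-\tfrac{\Pi^2}{2\sigma_*}.
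\]
By \eqref{reden},
\begin{equation}\label{Lam}
\Lambda\ge\tfrac12\big(\A\pi\cdot\pi-\Pi^2/\sigma_*\big)+s_c\,\A\mu\cdot\mu+c\|\eps\|^2-o(\delta^2).
\end{equation}
The first term on the right is nonnegative by Cauchy--Schwarz, and it vanishes only if $\pi$ is parallel to $\sigma$.

Introduce the time $d\tau=\delta\,dt$. Since $|\dot r|\lesssim\delta$ and $r\to\infty$, we have $\tau\to\infty$. The normalized state $\Xi=(I_k/\delta^2,e^{i\vartheta_k},\pi/\delta,\mu/\delta)$ stays in a compact set. The factor $\Gamma=\delta e^{\rho/2}$ satisfies $\Gamma\ge1$, and both $\log\delta$ and $\log\Gamma$ are Lipschitz in $\tau$. Moreover,
\begin{equation}\label{V}
V=\Gamma\,\Pi/\delta,\qquad\tfrac{dV}{d\tau}=-\Gamma\big(\Lambda/\delta^2+o(1)\big),\qquad\Lambda/\delta^2\ge-o(1).
\end{equation}

\textbf{Step 3. The case of equality.} Let $\tau_l\to\infty$. On $[\tau_l,\tau_l+1]$, rescale $I_k$, $\pi$, $\mu$ and $t$ by the appropriate powers of $\delta(\tau_l)$. A subsequence converges to a solution of \eqref{red} and \eqref{Lam} without error terms, in which some but not all of the $I_k$ may vanish.

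Suppose $\Lambda\equiv0$ for this limit. Then $\mu\equiv0$ and $\pi$ is parallel to $\sigma$. By \eqref{red}, we get $I_k\sin\vartheta_k=0$ and $I_k\cos\vartheta_k=c_0\sigma_k$, where $c_0\ne0$. As $\Lambda=0$, we must have $c_0>0$. Thus
\begin{equation}\label{eq}
e^{i\vartheta_k}=1,\qquad\mu=0,\qquad I_k=c_0\sigma_k,\qquad\pi=\pm\sqrt{8c_0/M_0}\,\sigma.
\end{equation}
These relations define two points $\Xi_\pm$. They are stationary for the normalized limit flow, and $V$ takes values $\pm V_*$ at them, with $V_*>0$.

In view of \eqref{V}, this compactness argument proves the following. For every small $\eta>0$ there is $c_\eta>0$ such that, for large $\tau$, one of two alternatives holds:
\begin{enumerate}
\item[(a)] $V(\tau+1)\le V(\tau)-c_\eta\Gamma(\tau+1)$;
\item[(b)] $|\Xi(\tau)-\Xi_\pm|\le\eta$ for one choice of sign. In this case $\Gamma\lesssim1$, so that $V(\tau)=\pm V_*+O(\eta)$ and $V(\tau+1)\le V(\tau)+o(1)$.
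\end{enumerate}

\textbf{Step 4. Conclusion.} If $\ell\ne\pm V_*$ and $\tau$ is large, the alternatives show that $V(\tau)\le\ell$ implies $V(\tau+1)\le\ell$. Hence $V$ has a limit in $[-\infty,\infty)$ along integer values of $\tau$.

If the limit is $-\infty$, then (a) holds at all large integers, and so $V\le-c_\eta\Gamma$ there. By \eqref{V}, we get $\Pi\le-c\delta$ at all large times. Then $\rho$ eventually decreases, contradicting $\rho\to\infty$.

The limit is therefore finite, and for each $\eta$ alternative (a) holds at only finitely many integers. Thus $\Xi$ converges to $\Xi_+$ or $\Xi_-$ along the integers, and then for all $\tau$, since these points are stationary. Convergence to $\Xi_-$ would again make $\rho$ decrease. So $\Xi\to\Xi_+$.

Now \eqref{red} and \eqref{eq} give $\frac d{dt}I_k^{-1/2}\to\sqrt{2/(M_0\sigma_k)}$, which is the stated law for $I_k$. Finally, $\Lambda=o(\delta^2)$, so \eqref{Lam} gives $\|\eps\|=o(\delta)=o(1/t)$.
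\end{proof}

\subsection{Refined estimates}
From now on $N=2$. We know that $\delta\sim1/t$ and $r\sim\log t$, so that $n\lesssim1/t$ and $|m|\lesssim t^{-2+}$.

\begin{proposition}\label{P:ref}
We have $\|\eps\|_{S(t)}\lesssim t^{-2+}$. After a translation, a rotation and a change of phase of $u$,
\begin{equation}\label{norm}
|\theta_j-t|+|x_j-x_j^*|\lesssim t^{-1+},\qquad|\omega_j-1|+|\xi_j-\tfrac12\dot x_j^*|\lesssim t^{-2+}.
\end{equation}
\end{proposition}

A $2$-cluster satisfying \eqref{norm} will be called \emph{normalized}. For the proof we use a localized linearized action, as in \cite{MM}. With $\varphi_j$ as in Section~\ref{S:mod}, let
\[
Bw=w+\sum_j(\omega_j-1+|\xi_j|^2)\varphi_jw+i\xi_j\cdot\big(\varphi_j\nabla w+\nabla(\varphi_jw)\big),
\]
and set $K=H+B$ and $G(w)=\ip{Kw}w$. As $B-1$ has coefficients of size $O(1/t)$, Lemma~\ref{L:coer} gives
\begin{equation}\label{coer}
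\|w\|^2\lesssim|G(w)|+|a(w)|^2+|b(w)|^2.
\end{equation}

\begin{lemma}\label{L:G}
If $i\partial_tw=Hw+h$, then $\frac d{dt}G(w)=2\ip{Kw}{-ih}+O\big(\frac{\|w\|^2}{t\log t}\big)$.
\end{lemma}

\begin{proof}
The terms that do not involve $h$ are
\[
\ip{\dot Bw}w+2\ip{Bw}{i\Delta w}-\ip{f''(R)(\partial_tR,w)}w-2\ip{f'(R)w}{iBw}.
\]
The first two are acceptable. Indeed, each of their terms contains either $\dot\omega_j$ or $\dot\xi_j$, or a derivative of $\varphi_j$ multiplied by $O(1/t)$.

Next, $\partial_tR=iBR+O(t^{-1}e^{-r/9}+t^{-2+})$ in $L^\infty$, so we may replace $\partial_tR$ by $iBR$. The last two terms are then minus the derivative of $\ip{f'(R)w}w$ in the direction $(iBR,iBw)$. The integrand $\RE(f'(R)w\,\bar w)$ is pointwise invariant under a common phase rotation of $R$ and $w$, so the phase part of $iB$ contributes nothing. After an integration by parts, the transport part contributes $O(|\xi_j|\|\nabla\varphi_j\|_{L^\infty}\|w\|^2)$.
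\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:ref}]
\textbf{Step 1. The remainder.} Let $\eps_*(t)=\sup_{s\ge t}\|\eps(s)\|=o(1/t)$. By \eqref{Str}, \eqref{eqeps}, Lemma~\ref{L:nl} and a continuity argument, $\|\eps\|_{S(t)}\lesssim\eps_*(t)+t^{-2+}$.

We apply Lemma~\ref{L:G} to $\eps$, with $-ih=i\Psi+i\cN-\partial_zR\cdot m$. By \eqref{id}, $K\partial_\alpha R$ lies within $O(1/t)$ in $L^2$ of the span of the $i\partial_\beta R$. Since $b(\eps)=0$, the term containing $m$ is $O(t^{-3+}\|\eps\|)$.

To remove the term containing $\Psi$, note that $\partial_t\Psi=i\Psi+O(t^{-3+})$ in $L^2$, by gauge covariance and Lemma~\ref{L:int}(i). Hence
\[
\tfrac d{dt}\ip\Psi\eps=\ip{K\eps}{i\Psi}-\ip{i\Psi}\cN-\ip\Psi{\partial_zR}\cdot m+O(t^{-3+}\|\eps\|).
\]
As $\Omega$ is antisymmetric, \eqref{modsys} gives $\ip\Psi{\partial_zR}\cdot m=-\cE\cdot m=O(t^{-3+}\|\eps\|)$. The pairing $\ip{i\Psi}\cN$ obeys the same bound. Therefore
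\[
\tfrac d{dt}\big[G(\eps)-2\ip\Psi\eps\big]=2\ip{K\eps}{i\cN}+O\big(\tfrac{\|\eps\|^2}{t\log t}+t^{-3+}\|\eps\|\big).
\]
We integrate from $t$ to $\infty$, using $\|\cN\|_{S^*(t)}\lesssim\|\eps\|_{S(t)}^2$ on unit intervals. By \eqref{coer}, \eqref{size} and Young's inequality, we obtain for large $t$
\[
\eps_*(t)^2\le O(t^{-4+})+\Phi(t),\qquad\Phi(t):=\int_t^\infty\eps_*(s)^2\,\frac{ds}s.
\]
This says that $-\frac d{dt}(t\Phi)\lesssim t^{-4+}$. Since $t\Phi\to0$, we get $\Phi\lesssim t^{-4+}$, and so $\eps_*\lesssim t^{-2+}$.

\textbf{Step 2. The parameters.} By Step 1, \eqref{modsys}, \eqref{rows} and Lemma~\ref{L:int}(iii),
\begin{align*}
\dot x_j&=2\xi_j+O(t^{-2+}),&M_0\dot\xi_j&=2\partial_{x_j}\U+O(t^{-3+}),\\
\dot\theta_j&=\omega_j+O(t^{-2+}),&s_cM_0\dot\omega_j&=2\partial_{\theta_j}\U+O(t^{-3+}).
\end{align*}
Summing in $j$ and integrating from infinity, we find that $\xi_1+\xi_2$ and $\omega_1+\omega_2-2$ are $O(t^{-2+})$. Thus $x_1+x_2$ and $\theta_1+\theta_2-2t$ converge at the rate $t^{-1+}$.

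The force is central, so $(x_2-x_1)\wedge(\xi_2-\xi_1)$ has derivative $O(t^{-3+})$. It tends to zero, and hence it is $O(t^{-2+})$. It follows that $\dot e=O(t^{-2+})$, so that $e$ converges at the rate $t^{-1+}$. Using the symmetries, we may assume that the three limits are $0$, $0$ and $e_1$, and that $\vartheta_1\to0$.

The bounded vector $W=(\vartheta_1,t(\omega_2-\omega_1))$ solves $t\dot W=\B_{k(t)}W+O(t^{-1+})$, where $k(t)\to-1/s_c$. The limiting eigenvalues have real part $\frac12$. Lemma~\ref{L:ode} with $\alpha=0$ gives $W=O(t^{-1+})$.

Finally, $v=2e\cdot(\xi_2-\xi_1)$ satisfies $\dot r=v+O(t^{-2+})$ and $\dot v=\frac8{M_0}\I'(r)+O(t^{-3+})$. Integrating the derivative of $v^2-\frac{16}{M_0}\I(r)$ from infinity shows that this quantity is $O(t^{-3+})$. As $v>0$, we obtain
\[
\dot r=4\sqrt{\I(r)/M_0}\,\big(1+O(t^{-1+})\big).
\]
Hence $r=r_*+O(t^{-1+})$ and $v=\dot r_*+O(t^{-2+})$. This proves \eqref{norm}.
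\end{proof}

\section{Construction of the special solutions}\label{S:con}

By Theorem~\ref{T:N} and Proposition~\ref{P:ref}, we may fix a normalized $2$-cluster $U$. In this section, $R$, $H$, $Y_j^\pm$, $a$ and $b$ are built from its parameters. We write $y^c=e^{-\lambda t}\sum_jc_jY_j^-$.

\begin{proposition}\label{P:con}
For each $c\in\R^2$ there is a solution $U^c$ of \eqref{NLS} such that
\[
\|U^c-U-y^c\|_{S(t)}\le t^{-1/2}e^{-\lambda t}\quad\text{for large }t.
\]
If $u$ solves \eqref{NLS} and $\|u-U\|_{S(t)}\lesssim e^{-\lambda t/2}$, then $u=U^c$ for a unique $c$.
\end{proposition}

By Lemma~\ref{L:ab} and \eqref{norm}, every solution of $i\partial_tw=Hw+h$ satisfies
\begin{equation}\label{aminus}
\big|\tfrac d{dt}\big(e^{\lambda t}a^-(w)\big)\big|\lesssim e^{\lambda t}\big(\|h\|+t^{-2+}\|w\|\big).
\end{equation}
The next lemma shows that $a^-$ controls all the other components.

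\begin{lemma}\label{L:exp}
Let $T$ be large, and suppose $i\partial_tw=Hw+h$ on $[T,\infty)$.

\textup{(i)} Suppose $\frac\lambda2\le\dot\Theta/\Theta\le\lambda$ and $X:=\sup_{t\ge T}\Theta\|w\|_{S(t)}<\infty$. Then
\[
X\lesssim\sup_{t\ge T}\Theta\|h\|_{S^*(t)}+\sup_{t\ge T}\Theta|a^-(w)|.
\]

\textup{(ii)} Suppose $\|h\|_{S^*(t)}\le\beta t^{-3/2}e^{-\lambda t}$. If $e^{\lambda t}\|w\|_{S(t)}$ is bounded and $e^{\lambda t}a^-(w)\to0$, then $\|w\|_{S(t)}\lesssim\beta t^{-1/2}e^{-\lambda t}$. Such a solution $w$ exists for every such $h$.
\end{lemma}

\begin{proof}
(i) Let $X'=\sup\Theta\|h\|_{S^*(t)}$. The system for $b$ in Lemma~\ref{L:ab} is triangular, since $Z$ depends only on $(\omega,\xi)$ and has only $(\theta,x)$ components. Integrating the equations for $b$, $a^+$ and $G$ from infinity gives
\[
\Theta\big(|b(w)|+|a^+(w)|\big)\lesssim X'+X/T,\qquad\Theta^2|G(w)|\lesssim X^2/T+XX'.
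\]
Now apply \eqref{coer} and \eqref{Str}, and absorb the terms containing $X$.

(ii) Take $\Theta=e^{\lambda t}$. By \eqref{aminus}, $e^{\lambda t}|a^-(w)|\lesssim\beta T^{-1/2}+T^{-1+}X$, and so (i) gives $X\lesssim\beta T^{-1/2}$. The same holds with $T$ replaced by any later time, which proves the estimate. For existence, truncate $h$ to $[T,l]$, solve backward from $w(l)=0$, and take a weak limit as $l\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:con}]
The function $U+w$ solves \eqref{NLS} if and only if $i\partial_tw=Hw+h(w)$, where $h(w)=f(U)+f'(R)w-f(U+w)$. By Lemma~\ref{L:nl} and Proposition~\ref{P:ref},
\begin{equation}\label{hw}
\|h(w)-h(w')\|_{S^*(t)}\lesssim\big(t^{-2+}+\|w\|_{S(t)}+\|w'\|_{S(t)}\big)\|w-w'\|_{S(t)}.
\end{equation}
By \eqref{id}, \eqref{norm} and Lemma~\ref{L:int}(i), we have $\|i\partial_ty^c-Hy^c\|\lesssim_ct^{-2+}e^{-\lambda t}$.

We look for $w=y^c+w_1$ with $\sup_{t\ge T}t^{1/2}e^{\lambda t}\|w_1\|_{S(t)}\le1$. On this ball, the source term in the equation for $w_1$ satisfies the hypothesis of Lemma~\ref{L:exp}(ii) with $\beta\lesssim_cT^{-1/2+}$. By \eqref{hw}, its Lipschitz constant in these norms is $O_c(T^{-1+})$. For $T$ large, the contraction mapping theorem yields $U^c$. Note that
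\[
e^{\lambda t}a_j^-(U^c-U)\to c_j\ip{Y^-}{iY^+}.
\]

Now let $w=u-U$ be $O(e^{-\lambda t/2})$ in $S(t)$. We apply Lemma~\ref{L:exp}(i) with $\Theta=\min\{e^{\lambda t},e^{\lambda(t+l)/2}\}$, for which $X<\infty$. Integrating \eqref{aminus} forward from $T$, and using \eqref{hw} and the fact that $e^{\lambda t}/\Theta$ is nondecreasing, we get $\Theta|a^-(w)|\lesssim C_T+T^{-1+}X$. Thus $X\lesssim C_T$ uniformly in $l$, and so $\|w\|_{S(t)}\lesssim e^{-\lambda t}$.

By \eqref{aminus}, $e^{\lambda t}a^-(w)$ now converges. There is a unique $c$ such that $e^{\lambda t}a^-(u-U^c)\to0$. Let $X=\sup_{t\ge T}e^{\lambda t}\|u-U^c\|_{S(t)}$. By \eqref{hw}, Lemma~\ref{L:exp}(ii) applies to $u-U^c$ with $\beta\lesssim T^{-1/2+}X$. Hence $X=0$ for $T$ large.
\end{proof}

\section{A uniqueness result}\label{S:uni}

If $u$ is a normalized $2$-cluster, then so is $u_s(t):=e^{-is}u(t+s)$ for every $s\in\R$. We now show that this accounts for all the remaining freedom, apart from $c$.

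\begin{proposition}\label{P:uni}
If $u$ is a normalized $2$-cluster, then there are unique $s\in\R$ and $c\in\R^2$ such that $u_s=U^c$. Moreover, $s=0$ if the values of $(x_2-x_1)\cdot e_1$ for $u$ and for $U$ differ by $o(1/t)$.
\end{proposition}

\begin{proof}
Write $u=R+\eps$ and $U=\tilde R+\tilde\eps$. Let $[\,\cdot\,]$ denote the value of a quantity for $u$ minus its value for $U$. In this proof, $H$, $G$, $a$ and $b$ refer to the parameters of $u$. Set
\[
w=\eps-\tilde\eps,\qquad D=\sum_j|[\theta_j]|+|[x_j]|+t|[\omega_j]|+t|[\xi_j]|.
\]
By Proposition~\ref{P:ref}, $D\lesssim t^{-1+}$ and $\|w\|_{S(t)}\lesssim t^{-2+}$.

\textbf{Step 1. The equation for $w$.} By Lemma~\ref{L:int}(i), the bound on $f'''$, and the bounds $\|\eps\|+\|\tilde\eps\|+|m|+|\tilde m|\lesssim t^{-2+}$, we have
\[
|[\cE]|\lesssim t^{-2+}\big(\|w\|+|[m]|\big)+t^{-4+}D.
\]
Subtracting the two systems \eqref{modsys} then gives $|[m]|\lesssim t^{-2+}(D+\|w\|)$. By \eqref{eqeps}, we have $i\partial_tw=Hw+h$, where
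\begin{align*}
-h={}&\big(f(R+\eps)-f(R+\tilde\eps)-f'(R)w\big)\\
&+\big(f(R+\tilde\eps)-f(R)-f(\tilde R+\tilde\eps)+f(\tilde R)\big)+[\Psi]+i[\partial_zR\cdot m].
\end{align*}
The two orthogonality conditions give $b_\alpha(w)=-\ip{\tilde\eps}{i[\partial_\alpha R]}$. Using Lemmas~\ref{L:nl} and~\ref{L:int}, we conclude that
\begin{equation}\label{hb}
\|h\|_{S^*(t)}+|b(w(t))|\lesssim t^{-2+}\Big(\sup_{[t,t+1]}D+\|w\|_{S(t)}\Big).
\end{equation}

\textbf{Step 2. The equations for the parameters.} Let
\[
v_j=\tfrac2{M_0}[P(R_j)],\qquad\nu_j=-\tfrac1{s_cM_0}[M(R_j)].
\]
These equal $2[\xi_j]$ and $[\omega_j]$ up to $O(t^{-2}D)$. Therefore
\[
\big|\tfrac d{dt}[x_j]-v_j\big|+\big|\tfrac d{dt}[\theta_j]-\nu_j\big|\lesssim t^{-2+}(D+\|w\|).
\]
By \eqref{modsys}, \eqref{rows}, Step 1 and Lemma~\ref{L:int}(iii),
\[
\big|\dot v_j-\tfrac4{M_0}[\partial_{x_j}\U]\big|+\big|\dot\nu_j-\tfrac2{s_cM_0}[\partial_{\theta_j}\U]\big|\lesssim t^{-3+}D+t^{-2+}\|w\|.
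\]
By \eqref{norm} and \eqref{I}, the Hessian of $\U$ between the two configurations equals its value at $x_j=x_j^*$, $\theta_1=\theta_2$, up to $O(t^{-3+})$. That value is diagonal in the sums and differences of the coordinates.

Let $\zeta$ be a scalar component of $[x_2\pm x_1]$ or $[\theta_2\pm\theta_1]$. Let $\zeta'$ be the matching component of $v_2\pm v_1$ or $\nu_2\pm\nu_1$. Then $W=(\zeta,t\zeta')$ solves
\begin{equation}\label{W}
t\dot W=\B_{k(t)}W+g,\qquad|g|\lesssim t^{-1+}(D+t\|w\|),
\end{equation}
where
\[
k(t)=\begin{cases}
0&\text{for the sums},\\
\frac8{M_0}t^2\I'(r_*)/r_*\to0&\text{for the components of $[x_2-x_1]$ normal to $e_1$},\\
-\frac4{s_cM_0}t^2\I(r_*)\to-\frac1{s_c}&\text{for $[\theta_2-\theta_1]$},\\
\frac8{M_0}t^2\I''(r_*)\to2&\text{for $[x_2-x_1]\cdot e_1$}.
\end{cases}
\]
Moreover, $D$ is comparable to the sum of all the $|W|$.

\textbf{Step 3. Choice of the time translation.} At this stage $g=O(t^{-2+})$. In the first three cases, the limiting eigenvalues have nonnegative real part. Lemma~\ref{L:ode} with $\alpha=\frac12$ gives $W=O(t^{-2+})$.

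In the last case, the limiting eigenvalues are $-1$ and $2$. Lemma~\ref{L:ode} with $\alpha=\frac54$ provides a particular solution of size $O(t^{-2+})$. The homogeneous equation has the solution $(\dot r_*,t\ddot r_*)$. Every bounded homogeneous solution is a multiple of this one, because their Wronskian is constant and tends to zero. Thus
\[
W=\gamma\,(\dot r_*,t\ddot r_*)+O(t^{-2+})\quad\text{for some }\gamma\in\R.
\]
By \eqref{norm}, replacing $u$ by $u_s$ changes $\gamma$ to $\gamma+s$. We choose $s=-\gamma$, so that $D\lesssim t^{-2+}$. Note that $\gamma=0$ under the hypothesis in the last sentence of the proposition. In particular $\gamma=0$ for each $U^c$, so no other choice of $s$ is possible.

\textbf{Step 4. Exponential decay.} The quantity
\[
\mathcal D(t)=\sup_{[t,t+1]}D+t^{1/2}\|w\|_{S(t)}
\]
is now $O(t^{-3/2+})$. Fix $T$ large and $l>T$. Define $\Theta$ by $\Theta(T)=1$, with $\dot\Theta/\Theta=\frac\lambda2$ on $[T,l]$ and $\dot\Theta/\Theta=\frac5{4t}$ on $[l,\infty)$. Then $X=\sup_{t\ge T}\Theta\mathcal D$ is finite. The constants below do not depend on $l$, and only $C_T$ depends on $T$.

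In \eqref{W} we have $|g|\lesssim t^{-1/3}X/\Theta$. Since $t^{-5/4}\Theta$ is nondecreasing, Lemma~\ref{L:ode} with $\alpha=\frac54$ gives
\[
\Theta D\lesssim T^{-1/3}X.
\]
Next we use \eqref{hb} in Lemma~\ref{L:ab}, integrating $a^+$ from infinity and $a^-$ from $T$. This gives
\[
|a(w)|+|b(w)|\lesssim t^{-2+}X/\Theta+C_Te^{-3\lambda t/4}.
\]
Integrating Lemma~\ref{L:G} from infinity, we obtain
\[
|G(w)|\lesssim\frac{X^2}{\Theta(t)^2}\int_t^\infty\Big(\frac1{s^2\log s}+s^{-5/2+}\Big)ds\lesssim\frac{X^2}{\Theta(t)^2\,t\log t}.
\]
Combining these bounds with \eqref{coer}, \eqref{Str} and \eqref{hb} yields $X\lesssim(\log T)^{-1/2}X+C_T$. We fix $T$ so that the first term is absorbed, and let $l\to\infty$. Then $\mathcal D\lesssim e^{-\lambda t/2}$, and hence $\|u_s-U\|_{S(t)}\lesssim e^{-\lambda t/2}$. Proposition~\ref{P:con} completes the proof.
\end{proof}

\section{Proofs of the main results}\label{S:pf}

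\begin{proof}[Proof of Theorem~\ref{T:log}]
Combine Propositions~\ref{P:mod} and~\ref{P:log} with \eqref{I}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:ex}]
Take the solutions of Proposition~\ref{P:con}, for which $U^0=U$. The first two properties follow from \eqref{norm}.

Let $\cO$ be a reflection with $\cO e_1=\pm e_1$. Then $U\circ\cO$ is a normalized $2$-cluster with the same value of $(x_2-x_1)\cdot e_1$ as $U$. By Proposition~\ref{P:uni}, $U\circ\cO=U^{c'}$ for some $c'$.

Suppose first that $\cO e_1=e_1$. As $Y^-$ is radial, Proposition~\ref{P:con} shows that $U^c\circ\cO=U^{c+c'}$ for all $c$. Since $\cO^2$ is the identity, $c'=0$. Such reflections generate all the orthogonal maps fixing $e_1$, which proves the axial symmetry.

If instead $\cO e_1=-e_1$, then $U^{(c_1,c_2)}\circ\cO=U^{(c_2,c_1)+c'}$. This affine involution of $\R^2$ has a fixed point. Moving the origin of the parameter $c$ to that point preserves the first two properties and completes the proof of the third.
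\end{proof}

\begin{proof}[Proof of Theorem~\ref{ T:cl}]
By Proposition~\ref{P:ref}, we may normalize $u$ by a translation, a rotation and a change of phase. Proposition~\ref{P:uni} then gives $u_s=U^c$ for some $s$ and $c$.

Suppose now that $e^{i\theta}U^c(t+s,\cO(x-x_0))=U^{c'}(t,x)$. The first property in Theorem~\ref{T:ex} forces $x_0=0$, $\cO e_1=\pm e_1$ and $e^{i(\theta+s)}=1$. By the third property, $U^c\circ\cO$ is the member of the family with parameter $(c_1,c_2)$ or $(c_2,c_1)$. The uniqueness in Proposition~\ref{P:uni} shows that $s=0$ and that $c'$ is one of these two pairs.
\end{proof}

\end{document}
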